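\documentclass[a4paper,twoside,12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\mot}{{\mathfrak h}}
\DeclareMathOperator{\chow}{CH}
\DeclareMathOperator{\alb}{Alb}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
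\newcommand{\tr}{{}^{\mathsf T}\kern-0.9pt}

\title[Bloch-type conjectures for pencils and quotients]{Bloch-type conjectures for pencils of abelian and Kummer surfaces and for quotients of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Bloch's generalized conjecture predicts that the $0$-cycles of a variety without holomorphic forms of degree $>r$ are supported in dimension $r$. This is proved for every threefold with a pencil of abelian surfaces, and for every quotient of such a threefold by a finite group preserving the pencil. The role played by the Jacobian fibration in the theorem of Bloch, Kas and Lieberman is taken over by a family of Shioda--Inose K3 surfaces. In arbitrary dimension the conjecture is proved, for cycles of all dimensions, for the finite quotients of abelian varieties which carry no $2$-form.
\end{abstract}
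\maketitle

\centerline{\tt MSC Classification 14C15, 14C30, 14J30}

\section{Introduction}

To a smooth complex projective variety $X$ one can attach two integers:
\begin{itemize}
\item $e(X)$, the largest degree of a non-zero holomorphic form;
\item $d(X)$, the smallest dimension of a closed subset $Z\subset X$ for which $\chow_0(Z)\to\chow_0(X)$ is onto.
\end{itemize}
Mumford's theorem \cite{Mum}, as generalized in \cite{B-S}, says that $e(X)\le d(X)$. Bloch's generalized conjecture for $0$-cycles asks for equality. For surfaces not of general type this is the theorem of Bloch, Kas and Lieberman \cite{B-K-L}. The remaining surfaces were settled recently in \cite{O1}.

In dimension three the conjecture is open in every non-negative Kodaira dimension. It has been verified for special families: quotients of quintics \cite{V1}, a weighted complete intersection of general type \cite{Pe}, quotients of multiple double covers \cite{Hu}. Barbieri-Viale \cite{BV} deduces it from the surface case for uniruled threefolds, for threefolds with a pencil of surfaces with $p_g=0$, and for threefolds with a smooth minimal model of Kodaira dimension $0$. He also explains why the method of \cite{O1} stops as soon as the members of the pencil have $p_g>0$. For such pencils there are the methods of Voisin \cite{V1,V3} and Peters \cite{Pe}. These require an ambient variety with small Chow groups, and they take the generalized Hodge conjecture as an input.

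The first result of this paper treats a whole class of pencils of surfaces with $p_g=1$, with neither assumption.

\begin{thmA}
Let $X'$ be a smooth projective threefold with a rational map to a curve whose general fibre is birational to an abelian surface. Let $G$ be a finite group, possibly trivial, of birational automorphisms of $X'$ which permute the fibres, and let $X$ be a smooth projective model of $X'/G$. Then $d(X)=e(X)$. In particular:
\begin{enumerate}
\item if $h^{3,0}(X)=0$, then $\chow_0(X)$ is supported on a surface and $H^3(X,\Q)$ is supported on a divisor;
\item if also $h^{2,0}(X)=0$, the Albanese map is an isomorphism from the integral Chow group of $0$-cycles of degree $0$ onto $\alb(X)$.
\end{enumerate}
\end{thmA}

The argument of \cite{B-K-L} replaces an elliptic surface with $p_g=q=0$ by its Jacobian, which has the same $0$-cycles and is rational. For abelian surfaces this step is not enough. A pencil over $\bP^1$ which has a section and no $3$-form can have Kodaira dimension $1$, and its Kummer quotient can have Kodaira dimension $1$ and no holomorphic forms at all (Example~\ref{ex:kummer}). The reason is that the local monodromy may be an automorphism of an abelian surface which fixes the $2$-form. It contributes to the canonical divisor but not to the Hodge line bundle.

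The remedy is to change the fibres. Every polarized abelian surface has the same transcendental lattice as a K3 surface in the unfolding of $y^2=x^3+s^7$. The moduli space of these K3 surfaces is a weighted projective space on which the Hodge line bundle is $\OO(1)$, so that the offending monodromy no longer produces multiple fibres. Over $\bP^1$ the new threefold is uniruled whenever it has no $3$-form, and its $0$-cycles control the Albanese kernels of the original fibres. The K3 partner of a single abelian surface is due to Shioda, Inose and Morrison \cite{Mo}; for principal polarizations explicit equations are given in \cite{Ku,C-D}. The proof of Theorem~A does not use \cite{O1}.

The second result holds in every dimension and concerns cycles of every dimension.

\begin{thmB}
Let $G$ be a finite group of automorphisms of an abelian variety $A$, not necessarily fixing the origin, with $H^{2,0}(A)^G=0$.
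\begin{enumerate}
\item Every smooth projective model $X$ of $A/G$ satisfies $d(X)=e(X)$.
\item If $H^{p,q}(A/G)=0$ whenever $p\ne q$ and $\min(p,q)\le s$, then rational and homological equivalence agree for $\Q$-cycles of dimension $\le s$ on $A/G$.
\end{enumerate}
\end{thmB}

The proof uses the Hodge conjecture for abelian varieties of CM type, established in the recent preprint \cite{O2}. The variety $A$ itself need not be of CM type. The point is that the absence of $2$-forms leaves only one other kind of factor, and that kind can be handled by representation theory, in the spirit of \cite{Ha}.

These theorems fall well short of the full conjecture, even for threefolds. Pencils of general K3 surfaces, elliptic threefolds, quotients of simply connected Calabi--Yau threefolds and threefolds of general type are not settled here.

\subsection*{Notation and conventions}
Varieties are irreducible and defined over $\C$. Chow groups have $\Q$-coefficients. A \emph{model} of a variety is a smooth projective variety birational to it. Up to \S\ref{sec:proofA}, the group $\chow_0$ and the numbers $d$, $e$, $h^{i,0}$ of a variety are those of a model. The points of any dense open subset generate $\chow_0$. For a smooth projective surface $S$, the Albanese kernel is $F^2(S)\subset\chow_0(S)$ and the transcendental lattice is $T(S)$.

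\section{Correspondences}

\subsection{Generalities}
Let $X$ and $Y$ be smooth and projective. A \emph{correspondence from $X$ to $Y$} is a class $\alpha\in\chow_{\dim X}(X\times Y)$. It pushes $0$-cycles forward and pulls holomorphic forms back. Restricting $\alpha$ to a desingularization of a subset which supports $\chow_0(X)$, one sees that
\begin{equation}\label{eq:support}
\alpha_*\chow_0(X)\text{ is supported in dimension }\le d(X).
\end{equation}
If $\alpha_*$ vanishes on $\chow_0(X)$, then $\alpha^*$ vanishes on all holomorphic forms \cite[Ch.~10]{V2}.

\begin{definition}
$X$ and $Y$ are \emph{$0$-equivalent} if there are correspondences in both directions which induce mutually inverse maps on $\chow_0$.
\end{definition}

By the two facts just recalled, $0$-equivalent varieties have the same $d$ and the same $h^{i,0}$.

\begin{lemma}\label{lem:equiv}
Let $p:X\dashrightarrow Z$ be dominant and defined on the dense open set $V$. Suppose that any two points of $V$ with the same image have the same class in $\chow_0(X)$. Then $X$ and $Z$ are $0$-equivalent.
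\end{lemma}
\begin{proof}
Choose a subvariety of $X$ which meets $V$ and is generically finite over $Z$, say of degree $n$. It defines a correspondence $\beta$ from $Z$ to $X$. For general $z\in Z$ and $x\in X$ one has $p_*\beta_*[z]=n[z]$ and $\beta_*p_*[x]=n[x]$.
\end{proof}

\begin{cor}\label{cor:uniruled}
Let $X$ be a uniruled threefold with a map to a curve $C$ whose general fibre $F$ is a surface of Kodaira dimension $0$. Then $d(X)=e(X)$.
\end{cor}
\begin{proof}
Let $X\dashrightarrow Z$ be the maximal rationally connected fibration \cite[IV.5]{Ko}. By Lemma~\ref{lem:equiv} it suffices to treat $Z$. Since $F$ is not uniruled, the general fibre of $X\dashrightarrow Z$ dominates $C$. So $X$ dominates $Z\times C$ and $F$ dominates $Z$. Hence $Z$ is a point, a curve or a surface which is not of general type, and \cite{B-K-L} applies.
\end{proof}

\subsection{Abelian varieties}
The Chow motive of an abelian variety decomposes as $\mot(A)=\bigoplus\mot^k(A)$, and multiplication by $n$ acts on $\mot^k(A)$ as $n^k$; see \cite{Kue}. In particular isogenies induce isomorphisms of motives, and translations by torsion points act trivially on Chow groups.

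\begin{cor}\label{cor:bundle}
Let $H$ be a finite group acting on a surface $S$ of Kodaira dimension $0$, and by translations on an elliptic curve $\tilde C$. If $S/H$ has no holomorphic $1$- or $2$-forms, then $(S\times\tilde C)/H\to\tilde C/H$ is a $0$-equivalence.
\end{cor}
\begin{proof}
Lemma~\ref{lem:equiv} applies to $(S\times\tilde C)/H\to S/H\times\tilde C/H$, since two points in a fibre lift to points which differ by a torsion translation of $\tilde C$. It applies to the projection onto $\tilde C/H$ because $\chow_0(S/H)=\Q$ by \cite{B-K-L}.
\end{proof}

Motives of abelian varieties are finite-dimensional, so their homologically trivial endomorphisms are nilpotent \cite{Ki}. Together with the Cayley--Hamilton theorem this gives the following standard fact, valid with rational or complex coefficients.

\begin{lemma}\label{lem:kimura}
Let $M$ be a direct summand of the motive of an abelian variety. An endomorphism of $M$ which is bijective on cohomology is invertible. In particular $M=0$ if $M$ has no cohomology.
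\end{lemma}

Finally, let $A$ be an abelian surface and put $\ell(x)=\frac12([x]-[-x])$. The Pontryagin product of three cycles of degree $0$ vanishes \cite{Bl}, so that $\ell(x)$ is the logarithm of $[x]$ for this product. Therefore
\begin{equation}\label{eq:ell}
\ell(x+y)=\ell(x)+\ell(y),\qquad [x]-[0]-\ell(x)\in F^2(A).
\end{equation}

\section{Pencils of K3 surfaces in normal form}

\subsection{The normal form}
Let $\C^*$ act on $\bA^{11}$, with coordinates $t_i$ of weight $i$ for
\[
i\in\{4,10,16,22,28\}\cup\{12,18,24,30,36,42\}.
\]
For $t\in\bA^{11}$ consider
\begin{gather*}
y^2=x^3+a(s)x+b(s),\\
a(s)=\sum_{j=0}^4t_{28-6j}s^j,\qquad b(s)=s^7+\sum_{j=0}^5t_{42-6j}s^j .
\end{gather*}
Viewing $a$ and $b$ as sections of $\OO(8)$ and $\OO(12)$, one gets a projective Weierstrass surface $W_t\to\bP^1$. Its discriminant has degree $14$ in $s$, so $W_t$ is normal. It is Gorenstein, and $\omega_t=dx\wedge ds/y$ generates its dualizing sheaf. For $r\in\C^*$ the substitution $(x,y,s)\mapsto(r^{14}x,r^{21}y,r^6s)$ is an isomorphism $W_t\to W_{r\cdot t}$, and
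\begin{equation}\label{eq:weight}
\omega_{r\cdot t}\text{ pulls back to }r^{-1}\omega_t .
\end{equation}

\begin{lemma}\label{lem:lc}
For $t\ne0$ the surface $W_t$ is log canonical.
\end{lemma}
\begin{proof}
Over a point where $\ord a<4$ or $\ord b<6$ there are at worst rational double points \cite{Kas}. This includes $s=\infty$, where $\ord b=5$. At any other point $s_0$ put $\sigma=s-s_0$. Then $a=\lambda\sigma^4$, and $b=\mu\sigma^6+\sigma^7$ with $\mu=7s_0$ because $b$ has no term in $s^6$. Since $t\ne0$, one has $(\lambda,\mu)\ne(0,0)$. Blow up with weights $(1,2,3)$ for $(\sigma,x,y)$. With $x=\sigma^2\xi$ and $y=\sigma^3\zeta$ the surface becomes
\[
\zeta^2=\xi^3+\lambda\xi+\mu+\sigma .
\]
The blow-up is smooth along the exceptional curve, which is a smooth or nodal cubic. The form $\omega_t=d\xi\wedge d\sigma/(\sigma\zeta)$ has a simple pole along that curve.
\end{proof}

Let $\mathcal T\subset\bA^{11}\setminus\{0\}$ be the open set where $W_t$ has only rational double points. For $t\in\mathcal T$ the minimal resolution $Y_t$ is a K3 surface with a fibre of type $II^*$ at infinity. The components of this fibre and the zero section span a unimodular lattice. Its orthogonal complement in $H^2(Y_t,\Z)$ is the even unimodular lattice $N$ of signature $(2,10)$. Put
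\[
\Omega=\{\omega\in N\otimes\C\mid \omega\cdot\omega=0,\ \omega\cdot\bar\omega>0\}.
\]
The Torelli theorem for these surfaces takes the following form.

\begin{prop}[\cite{Br,Lo}, see also \cite{H-U}]\label{prop:torelli}
Sending $t$ to the class of $\omega_t$ gives an isomorphism of analytic spaces $\mathcal T\to\Omega/O(N)$.
\end{prop}

Let $\tau:\Omega\to\mathcal T$ be the inverse map. By \eqref{eq:weight} one has $\tau(r\omega)=r^{-1}\cdot\tau(\omega)$.

\subsection{Families over a curve}
Let $C$ be a smooth projective curve with function field $K$, and let $t\in\mathcal T(K)$. Let $Y\to C$ be a model of the resulting threefold whose general fibre is the K3 surface $Y_{t(u)}$, $u\in C$.

For $p\in C$ let $n_p$ be the least integer such that $\ord_p(t_i)+in_p\ge0$ for all $i$, and put $\cL=\OO_C(\sum n_pp)$. Then $t_i\in H^0(C,\cL^i)$, and in a local trivialization of $\cL$ one has
\begin{equation}\label{eq:minimal}
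\min_i\ \ord_p(t_i)/i<1 .
\end{equation}
Some $t_i$ is non-zero, so $\deg\cL\ge0$. Rescaling $t$ by an element of $K^*$ does not change $\cL$ up to isomorphism. The surfaces $W_{t(u)}$ glue to a normal projective Gorenstein threefold $\pi:W\to C$, birational to $Y$. By \eqref{eq:weight},
\begin{equation}\label{eq:canonical}
K_W=\pi^*(K_C\otimes\cL).
\end{equation}

\begin{lemma}\label{lem:forms}
Every section of $K_C\otimes\cL$ defines a holomorphic $3$-form on $Y$.
\end{lemma}
\begin{proof}
Trivialize $\cL$ near $p$ and let $z$ be a local parameter. One has to show that $dz\wedge\omega_t$ is regular on $Y$ over a neighbourhood of $p$. Write the minimum in \eqref{eq:minimal} as $k/n$ with $0\le k<n$. After the base change $z=w^n$ one has $t=w^k\cdot t'$, with $t'$ regular and $t'(0)\ne0$. Let $W'$ be the total space of the family $W_{t'(w)}$.

Its central fibre $W'_0$ is log canonical by Lemma~\ref{lem:lc}. By inversion of adjunction \cite{Kaw} the pair $(W',W'_0)$ is log canonical near $W'_0$. As $W'_0$ is a Cartier divisor, every divisor over $W'$ with centre in $W'_0$ has discrepancy $\ge0$. The generic fibre has rational double points, so $W'$ has canonical singularities near $W'_0$. Thus $dw\wedge\omega_{t'}$ is regular on a resolution.

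By \eqref{eq:weight}, the form $dz\wedge\omega_t$ pulls back to $nw^{n-1-k}dw\wedge\omega_{t'}$, which is regular since $k<n$. A form which becomes regular on a proper, surjective, generically finite cover is regular.
\end{proof}

\begin{prop}\label{prop:K3}
Suppose that $h^{3,0}(Y)=0$. Then one of the following holds:
\begin{enumerate}
\item[(a)] $\chow_0(Y)\to\chow_0(C)$ is an isomorphism;
\item[(b)] $C=\bP^1$, and $Y$ is birational over $C$ to $S\times\bP^1$ for a K3 surface $S$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{lem:forms} one has $H^0(K_C\otimes\cL)=0$. Since $\deg\cL\ge0$, Riemann--Roch leaves three possibilities.

If $C=\bP^1$ and $\cL$ is trivial, $t$ is constant after rescaling. This is (b).

Suppose that $C$ is elliptic and that $\cL$ is non-trivial of degree $0$. A power of $\cL$ has a section, so $\cL$ has finite order $m>1$. On the associated \'etale cover $\tilde C$ the family becomes constant, say with fibre $S$, and $Y$ is birational to $(S\times\tilde C)/\mu_m$. By \eqref{eq:weight} the group $\mu_m$ acts non-trivially on the $2$-form of $S$. Corollary~\ref{cor:bundle} gives (a).

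Suppose finally that $C=\bP^1$ and $\cL=\OO(1)$. General complete intersection curves on $W$ lie in the smooth locus, and by \eqref{eq:canonical} they have negative canonical degree. So $Y$ is uniruled \cite{M-M}, and $d(Y)=e(Y)$ by Corollary~\ref{cor:uniruled}. It remains to see that $e(Y)=0$.

Neither the base nor the general fibre has $1$-forms. Hence $Y$ has none, and a non-zero $2$-form on $Y$ would restrict to the generic fibre as $r\omega_t$ with $r\in K^*$. Holomorphic forms on $Y$ are closed, so the periods of $r\omega_t$ would be locally constant. Then $r^{-1}\cdot t=\tau(r\omega_t)$ would be constant and $\cL$ would be trivial, a contradiction.
\end{proof}

\section{The Shioda--Inose partner of a pencil}\label{sec:SI}

Let $(A,h,\eta)$ be a complex abelian surface with a polarization and a non-zero holomorphic $2$-form. For each value of $h^2$ fix $v,w$ in the negative definite lattice $E_8(-1)$ with
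\[
v^2=-h^2,\qquad v\cdot w=1 .
\]
Such vectors exist. Indeed, take roots $v_0,w$ with $v_0\cdot w=1$. Their orthogonal complement $E_6(-1)$ contains four orthogonal roots. By Lagrange's theorem it contains a vector $v_1$ of square $2-h^2$, and one puts $v=v_0+v_1$.

In $H^2(A,\Z)\oplus E_8(-1)$ the vectors $h+v$ and $w$ span a unimodular hyperbolic plane. Its orthogonal complement is even and unimodular of signature $(2,10)$, hence isometric to $N$, and its complexification contains $\eta$. So there is a well defined point
\[
t(A,h,\eta)=\tau(\eta)\in\mathcal T ,
\]
depending only on the isomorphism class of the triple. For this value of $t$ there is a Hodge isometry
\begin{equation}\label{eq:isometry}
T(A)\longrightarrow T(Y_t),\qquad \eta\mapsto\omega_t .
\end{equation}
The coordinate $t_i(A,h,\eta)$ is holomorphic in the triple and homogeneous of degree $-i$ in $\eta$. It is thus a Siegel modular form of genus two and weight $i$ for polarizations of the given type. By the Koecher principle it is algebraic.

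\begin{lemma}\label{lem:fibre}
\begin{enumerate}
\item There is a correspondence $\alpha$ from $Y_t$ to $A$ with $\alpha^*\eta=\omega_t$.
\item Any correspondence $\alpha$ from $Y_t$ to $A$ with $\alpha^*\eta\ne0$ maps $F^2(Y_t)$ onto $F^2(A)$, and its transpose satisfies $(\tr\alpha)^*\omega_t\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eq:isometry} and \cite[Theorem 6.3]{Mo}, $Y_t$ has a rational map of degree two onto a Kummer surface whose transcendental lattice is $T(A)$ with the form doubled. A K3 surface of Picard number $\ge12$ is determined by its transcendental Hodge lattice, so this is the Kummer surface of $A$. Hence some isomorphism $T(A)_\Q\to T(Y_t)_\Q$ is algebraic. It differs from \eqref{eq:isometry} by a Hodge endomorphism of $T(A)_\Q$. This is algebraic too, as the Hodge conjecture holds for $A\times A$ \cite{M-Z}.

(2) The Hodge structures $T(A)_\Q$ and $T(Y_t)_\Q$ are simple. So $\alpha$ induces an isomorphism between them, and so does its adjoint $\tr\alpha$. The transcendental motive of $A$ is a direct summand of $\mot(A)$ with cohomology $T(A)_\Q$ and with group of $0$-cycles $F^2(A)$ \cite{K-M-P}. By Lemma~\ref{lem:kimura}, $\alpha\circ\tr\alpha$ induces an automorphism of it. Correspondences between surfaces respect Albanese kernels, and the assertion follows.
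\end{proof}

Now let $A$ be an abelian surface over the function field $K'$ of a curve $C'$. Let $G$ be a finite group which acts on $C'$, and acts compatibly and faithfully on $A$, respecting the group law. Put $C=C'/G$ and $K=\C(C)$. Let $G_0$ be the subgroup acting trivially on $C'$, and assume that
\begin{equation}\label{eq:symplectic}
G_0\text{ acts trivially on }H^0(A,\Omega^2_{A/K'}).
\end{equation}
By Hilbert's Theorem 90 this space has a $G$-invariant generator $\eta$. Choose a $G$-invariant polarization $h$. Spread $A$ out to an abelian scheme $\mathcal A$ over a $G$-stable open set $U'\subset C'$, which will be shrunk when necessary. Let $X\to C$ be a model of $\mathcal A/G$, and let $q$ be the correspondence given by the quotient map.

The functions $u\mapsto t_i(A_u,h,\eta_u)$ are algebraic and $G$-invariant, so they define a point $t\in\mathcal T(K)$. Call the associated threefold $Y\to C$ the \emph{partner} of $X$.

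\begin{prop}\label{prop:partner}
\begin{enumerate}
\item If $h^{3,0}(X)=0$, then $h^{3,0}(Y)=0$.
\item There is a correspondence $\beta$ from $Y$ to $X$ such that, for all $u\in U'$,
\[
q_*F^2(A_u)\subset\beta_*\ker\bigl(\chow_0(Y)\to\chow_0(C)\bigr).
\]
\item In case {\rm(b)} of Proposition~\ref{prop:K3} one has $h^{2,0}(X)\ne0$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) A holomorphic $3$-form on $Y$ is of the shape $\theta\wedge\omega_t$, with $\theta$ a rational $1$-form on $C$. Since \eqref{eq:isometry} is an isometry, $\eta_u$ and $\omega_{t(u)}$ have the same $L^2$-norm. So $\theta\wedge\eta$ is a $G$-invariant rational $3$-form of finite $L^2$-norm. It descends to a square integrable, hence holomorphic, $3$-form on $X$.

(2) Put $Y'=Y\times_CU'$. For each $u\in U'$, Lemma~\ref{lem:fibre} gives a cycle $\alpha_u$ on $Y'_u\times A_u$ with $\alpha_u^*\eta_u=\omega_{t(u)}$. The $2$-cycles with rational coefficients in the fibres of $Y'\times_{U'}\mathcal A$ fall into countably many algebraic families. So one family, with smooth irreducible base $\Theta$ dominating $U'$, contains $\alpha_u$ for uncountably many $u$.

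On $\Theta$ the ratio $\alpha^*\eta/\omega_t$ is holomorphic. It depends only on the cohomology class of the cycle, so it is locally constant on the fibres of $\Theta\to U'$. After shrinking $U'$, it is therefore a function on a connected curve finite over $U'$. It takes the value $1$ uncountably often, so it is identically $1$.

Restrict the family to a curve in $\Theta$ dominating $U'$, push forward, divide by the degree, and average over $G$. The result is a $G$-invariant relative cycle $\alpha$ with $\alpha_u^*\eta_u=\omega_{t(u)}$ for all $u$ in a smaller $U'$. Let $\beta$ be the closure of its image in $Y\times X$. Let $z$ be a $0$-cycle of degree $0$ on $Y'_u$, viewed on the corresponding fibre of $Y$. By invariance,
\[
\beta_*z=[K':K]\;q_*(\alpha_u)_*z .
\]
Now apply Lemma~\ref{lem:fibre}(2).

(3) Pull the $2$-form of $S$ back to $Y$, and then to $X$ by $\tr\beta$. On a general $A_u$ the result becomes a non-zero multiple of $(\tr\alpha_u)^*\omega_{t(u)}$. It is non-zero by Lemma~\ref{lem:fibre}(2).
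\end{proof}

\section{Controlling $0$-cycles on pencils of abelian surfaces}\label{sec:proofA}

\subsection{Pencils with a section and without $2$-forms}
The partner takes care of the Albanese kernels of the fibres. The classes $\ell(x)$ need a separate argument.

\begin{prop}\label{prop:neron}
Let $A$ be an abelian surface over $K=\C(C)$, and let $J$ be a model of its total space. If $h^{2,0}(J)=h^{3,0}(J)=0$, then $d(J)=e(J)$.
\end{prop}

Let $f:\cN\to C$ be the N\'eron model \cite{B-L-R}, and let $\cE$ be the rank two bundle on $C$ of invariant relative $1$-forms. One may take for $J$ a compactification of $\cN$ which maps to $C$. A section of $K_C\otimes\cE$ defines a $2$-form on $\cN$, through the inclusion $f^*K_C\otimes\Omega^1_{\cN/C}\subset\Omega^2_{\cN}$.

\begin{lemma}\label{lem:neron}
These $2$-forms are holomorphic on $J$.
\end{lemma}
\begin{proof}
Let $D$ be a component of multiplicity $m$ of the fibre of $J$ over $p$, and let $z$ be a local parameter at $p$. Let $\cN_1$ be the N\'eron model after the base change $z=w^m$. By \cite[Theorem 4.2]{Ed}, $\cN$ is the locus fixed by $\mu_m$ in the Weil restriction of $\cN_1$. So $\Lie\cN=(\Lie\cN_1)^{\mu_m}$. If $v_1,v_2$ is a basis of $\Lie\cN_1$ consisting of eigenvectors, then $\Lie\cN$ has a basis $w^{a_1}v_1,w^{a_2}v_2$ with $0\le a_j<m$.

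Hence, for a local section $\theta$ of $\cE$, the relative form $w^{m-1}\theta$ is regular on $\cN_1$. So is $dz\wedge\theta=m\,dw\wedge w^{m-1}\theta$. Above a general point of $D$, the normalized base change of $J$ is smooth over the $w$-curve, and therefore maps to $\cN_1$. Thus $dz\wedge\theta$ becomes regular on a finite cover of a neighbourhood of that point, and it has no pole along $D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:neron}]
Let $g$ be the genus of $C$. By Lemma~\ref{lem:neron} one has $H^0(K_C\otimes\cE)=0$, so Riemann--Roch gives $\deg\cE\le2-2g$.

Suppose that $g=0$. One has $K_\cN=f^*\mathcal D$, where $\mathcal D=K_C\otimes\det\cE$ has degree $\le0$. A non-zero $m$-canonical form on $J$ restricts to a section of $\mathcal D^m$. Then $\mathcal D$ is trivial, and the form is the $m$-th power of a rational $3$-form. That $3$-form has no poles on $J$, contrary to the hypothesis. So $J$ has Kodaira dimension $-\infty$. It is therefore uniruled \cite{Mi,Mori}, and Corollary~\ref{cor:uniruled} applies.

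Suppose that $g\ge1$. Choose a Galois cover $\pi:C_1\to C$ over which $A$ has semi-abelian reduction. Let $\cE_1\subset\pi^*\cE$ be the bundle of invariant $1$-forms of the new N\'eron model. One has $\deg\cE_1\ge0$, with equality only if $A$ is isotrivial \cite[V.2.2]{F-C}. It follows that $g=1$, that $\cE_1=\pi^*\cE$, and that $A$ is isotrivial.

Take $C_1$ so large that the N\'eron model is $A_0\times C_1$. The inertia groups act trivially on the fibres of $\pi^*\cE=\cE_1$, hence on $A_0$. So $J$ is birational to $(A_0\times\tilde C)/H$, where $\tilde C\to C$ is \'etale with group $H$. Since $J$ dominates $(A_0/H)\times C$ and has no $2$-forms, $A_0/H$ has no $1$- or $2$-forms. By Corollary~\ref{cor:bundle}, $J$ is $0$-equivalent to $C$.
\end{proof}

\subsection{Proof of Theorem A}
Let $C'$ be the base of the pencil and $K'=\C(C')$. The generic fibre is birational over $K'$ to its Albanese torsor $P$, a torsor under an abelian surface $A$. The group $G$ acts on $P$ and on $A$. Choose a $G$-invariant effective $0$-cycle $p_1+\dots+p_n$ on $P$, with $n>0$. The map
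\begin{equation}\label{eq:torsor}
P\to A,\qquad x\mapsto\sum_j(x-p_j)
\end{equation}
is $G$-equivariant, and its fibres are the orbits of the $n$-torsion translations. By Lemma~\ref{lem:equiv} it induces a $0$-equivalence between the quotients of the total spaces. So one may assume that $P=A$ and that $G$ acts faithfully. From now on the notation is that of \S\ref{sec:SI}.

Suppose first that \eqref{eq:symplectic} fails. The general fibre $A_u/G_0$ then has $p_g=0$, and one argues as in \cite{BV}. Let $E$ be the largest quotient of $A$ on which $G_0$ acts trivially. It has dimension $\le1$, and $E_u$ is isogenous to the Albanese variety of $A_u/G_0$. By \cite{B-K-L} and Lemma~\ref{lem:equiv}, $X$ is $0$-equivalent to the total space of $E/G$. This is a curve or an elliptic surface, and \cite{B-K-L} applies once more.

Suppose now that \eqref{eq:symplectic} holds. If $h^{3,0}(X)\ne0$ there is nothing to prove, so assume $h^{3,0}(X)=0$. By \eqref{eq:ell},
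\[
\chow_0(X)=R_0+R_1+R_2,
\]
where $R_0$, $R_1$, $R_2$ are spanned respectively by the classes $q_*[0_u]$, the classes $q_*\ell(x)$ with $x\in A_u$, and the groups $q_*F^2(A_u)$, for $u\in U'$.

The group $R_0$ is the image of $\chow_0(C)$ under the zero section. Next, let $\Gamma\subset\mathcal A$ be a relatively ample effective divisor. Its points generate each $A_u$, so by \eqref{eq:ell} the group $R_1$ is supported on the image of $\Gamma\cup-\Gamma$. Finally, by Propositions~\ref{prop:partner} and~\ref{prop:K3}, either $R_2=0$, or the partner is birational to $S\times\bP^1$. In the second case $R_2$ is supported on a surface by \eqref{eq:support}. In all cases $d(X)\le2$. This finishes the proof when $h^{2,0}(X)\ne0$.

Assume therefore that $h^{2,0}(X)=0$. If $G_0$ is trivial, $A$ descends to an abelian surface over $K$, of which $X$ is a model, and Proposition~\ref{prop:neron} applies.

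If $G_0$ is not trivial, one first notes that $R_2=0$ by Proposition~\ref{prop:partner}(3). Moreover $G_0$ acts on $\Lie A$ as a non-trivial finite subgroup of $SL_2$, so it fixes no non-zero vector. Hence $\sum_{g\in G_0}g$ is the zero endomorphism of $A$, and
\[
|G_0|\;q_*\ell(x)=q_*\ell\Bigl(\sum_{g\in G_0}gx\Bigr)=0 .
\]
So $\chow_0(X)=R_0$, and $d(X)\le d(C)=e(C)\le e(X)$.

This proves $d(X)=e(X)$. The statement on $H^3$ follows from the decomposition of the diagonal \cite{B-S}, and the integral statement from Roitman's theorem on torsion \cite{Ro}.\qed

\section{Quotients of abelian varieties}

Motives are contravariant and $\bL$ is the Lefschetz motive. One puts $\chow_i(M)=\Hom(M,\bL^i)$, so that
\[
\chow_i(A/G)=\bigoplus_k\chow_i(\mot^k(A)^G).
\]
Schur functors of summands of $\mot^1$ are normalized so as to induce the usual ones on cohomology. With this convention $\mot^k(A)=\bigwedge^k\mot^1(A)$ \cite{Kue}.

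\begin{definition}
A motive $M$ is \emph{of type $(k;c)$} if it is a direct summand of a finite sum of motives $\mot^{k-2j}(A')\otimes\bL^j$, with $A'$ an abelian variety and $c\le j\le k/2$.
\end{definition}

A tensor product of motives of types $(k;c)$ and $(k';c')$ is of type $(k+k';c+c')$. The property can be checked with complex coefficients, since it says that the identity of $M$ lies in the span of certain composites.

\subsection{The CM case}
Two results are quoted. First, every Hodge class on a complex abelian variety of CM type is algebraic \cite{O2}. Secondly, every effective polarizable Hodge structure of CM type and weight $n$ embeds in a sum of groups $H^n(B',\Q)$, with $B'$ of CM type \cite{Ab}.

\begin{lemma}\label{lem:CM}
Let $B$ be of CM type and let $M$ be a direct summand of $\mot^b(B)$ with rational coefficients. If $H^{b-i,i}(M)=0$ for all $i<c$, then $M$ is of type $(b;c)$.
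\end{lemma}
\begin{proof}
The Hodge structure $H^b(M)(c)$ is effective. So $H^b(M)$ is a direct summand of the cohomology of a sum $M'$ of motives $\mot^{b-2c}(B')\otimes\bL^c$, with $B'$ of CM type. The inclusion and the projection are Hodge classes on the varieties $B\times B'$, so they come from morphisms $M\to M'\to M$. The composite is invertible by Lemma~\ref{lem:kimura}.
\end{proof}

\subsection{Quotients without $2$-forms}

\begin{theorem}\label{thm:motive}
Let $A$ and $G$ be as in Theorem~B. If $H^{k-i,i}(A)^G=0$ for all $i<c$, then $\mot^k(A)^G$ is of type $(k;c)$.
\end{theorem}
\begin{proof}
The map \eqref{eq:torsor}, formed with the orbit of the origin, is an isogeny followed by a translation. It carries the action of $G$ to its linear part. So one may assume that $G$ fixes the origin.

Put $V=H^{1,0}(A)$ and write $H^1(A,\C)=\bigoplus_\rho\rho\otimes H_\rho$, the sum running over the irreducible representations of $G$ which occur. The hypothesis $(\bigwedge^2V)^G=0$ has two consequences.
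\begin{itemize}
\item If $\rho\not\cong\bar\rho$, then $\rho$ and $\bar\rho$ do not both occur in $V$. So $H_\rho$ is purely of type $(1,0)$ or purely of type $(0,1)$.
\item If $\rho\cong\bar\rho$, then $\rho$ has the same multiplicity in $V$ and in $\bar V$. This multiplicity is $1$, since $\rho\otimes\rho$ has an invariant. So $H_\rho$ has dimension $2$, with Hodge types $(1,0)$ and $(0,1)$. Also $(\bigwedge^2\rho)^G=0$, so that $\rho$ is orthogonal.
\end{itemize}
The self-conjugate characters form a Galois stable set. Hence $A$ is $G$-isogenous to a product $R\times B$, where $H^1(R)$ collects the self-conjugate $\rho$ and $H^1(B)$ the others. The Hodge decomposition of $H^1(B)$ is cut out by the centre of $\C[G]$. So the Mumford--Tate group of $B$ is commutative, and $B$ is of CM type.

With complex coefficients write $\mot^1(R)=\bigoplus\rho\otimes W_\rho$, where $W_\rho$ has cohomology $H_\rho$. A $G$-invariant polarization induces a non-degenerate alternating form on each $H_\rho$. So there are morphisms between $\bigwedge^2W_\rho$ and $\bL$ in both directions which are bijective on cohomology. By Lemma~\ref{lem:kimura} one has $\bigwedge^2W_\rho\cong\bL$, and $S_\lambda W_\rho=0$ for every partition $\lambda$ with more than two rows. For $\lambda=(p+j,j)$ the motive $S_\lambda W_\rho$ is a summand of $W_\rho^{\otimes p}\otimes\bL^j$, and its cohomology contains a non-zero class of Hodge type $(p+j,j)$.

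Cauchy's formula gives
\[
\mot^a(R)=\bigoplus_\lambda U_\lambda\otimes M_\lambda,\qquad
U_\lambda=\bigotimes_\rho S_{\lambda'_\rho}\rho,\quad
M_\lambda=\bigotimes_\rho S_{\lambda_\rho}W_\rho .
\]
Here $\lambda=(\lambda_\rho)$ runs over the families of partitions with at most two rows and total size $a$, a prime denotes the transposed partition, and $G$ acts on $U_\lambda$ only. Let $j(\lambda)$ be the total length of the second rows. If $j(\lambda)=j$, then $M_\lambda$ is of type $(a;j)$ and $H^{a-j,j}(M_\lambda)\ne0$.

Fix $a$ and $j$, and put $b=k-a$. It suffices to show that
\begin{equation}\label{eq:piece}
M_\lambda\otimes\bigl(U_\lambda\otimes\mot^b(B)\bigr)^G
\end{equation}
is of type $(k;c)$ whenever $j(\lambda)=j$. This is clear if $j\ge c$, so let $j<c$.

Let $\Sigma$ be the set of irreducible constituents of the $U_\lambda$ with the given $a$ and $j$. Galois conjugation permutes the $\rho$ which occur in $H^1(R)$, hence also these $U_\lambda$. So $\Sigma$ is Galois stable, and in particular stable under duality. The sum $\varepsilon$ of the central idempotents of its members therefore lies in $\Q[G]$. In \eqref{eq:piece} one may replace $\mot^b(B)$ by $\varepsilon\mot^b(B)$.

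Suppose that $\varepsilon H^{b-i,i}(B)\ne0$. Then $H^{b-i,i}(B)$ contains a member of $\Sigma$, whose dual occurs in some $U_\nu$ with $j(\nu)=j$. It follows that
\[
0\ne H^{a-j,j}(M_\nu)\otimes\bigl(U_\nu\otimes H^{b-i,i}(B)\bigr)^G\subset H^{k-i-j,\,i+j}(A)^G ,
\]
and so $i\ge c-j$. By Lemma~\ref{lem:CM} the motive $\varepsilon\mot^b(B)$ is of type $(b;c-j)$. Hence \eqref{eq:piece} is of type $(k;c)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
A motive of type $(k;c)$ has $\chow_i=0$ for $i<c$.

(1) The holomorphic forms on $X$ are the invariant forms on $A$, and $\chow_0(X)=\chow_0(A)^G$. For $k>e(X)$, Theorem~\ref{thm:motive} with $c=1$ gives $\chow_0(\mot^k(A)^G)=0$. For $k\le e(X)$, the motive $\mot^k(A)$ is a summand of the motive of a product of $k$ curves. By \eqref{eq:support} its contribution to $\chow_0(X)$ is supported in dimension $\le k$.

(2) For $k>2s$ the theorem applies with $c=s+1$, so $\mot^k(A)^G$ has no cycles of dimension $\le s$. For $k\le2s$ it applies with $c=\lceil k/2\rceil$. Then $\mot^k(A)^G$ is zero or a sum of copies of $\bL^{k/2}$, and its Chow groups inject into cohomology.
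\end{proof}

\section{Examples}

\begin{example}\label{ex:kummer}
Let $f,g_1,g_2\in\C[z]$ be general cubic polynomials and let $l$ be general of degree one. Consider the elliptic curves
\[
E_1:\ y^2=x^3+fl\,x+f^2,\qquad E_2:\ y^2=x^3+f^3g_1\,x+f^5g_2
\]
over $\C(z)$. At the three roots of $f$ they have reduction of types $III$ and $III^*$ respectively. Their other singular fibres are nodal and lie over distinct points. Let $J$ be a model of the total space of $E_1\times E_2$, and let $X$ be a model of $J/\pm1$. Let $\eta$ be the product of the two forms $dx/y$. The $3$-form $\psi=dz\wedge\eta$ vanishes to order $2$ along the fibre at infinity. Away from that fibre and the roots of $f$, it generates the canonical bundle of the fibre product of the minimal elliptic surfaces.

Near a root $z_0$ of $f$, the base change $z-z_0=w^4$ gives good reduction, and $w^4\eta$ generates the Hodge line. The square of the monodromy, composed with $-1$, is a reflection. So $X$ is locally birational to the quotient by $\mu_4$ of a smooth family over the disc with coordinate $v=w^2$. The singularities are of types $\frac14(2,1,3)$ and $\frac12(0,1,1)$, hence canonical, and $\psi=2v^{-1}dv\wedge w^4\eta$. Thus, for a polynomial $\varphi(z)$, the form $\varphi\,\psi^m$ is holomorphic on $X$ exactly when
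\[
f^{\lceil m/2\rceil}\text{ divides }\varphi\quad\text{and}\quad\deg\varphi\le2m .
\]
Hence $p_g(X)=0$ and $P_{2k}(X)=k+1$. So $X$ has Kodaira dimension $1$, and neither $X$ nor $J$ is uniruled.

The Iitaka fibres of $X$ are Kummer surfaces with varying periods, so $X$ has no $1$- or $2$-forms either. By Theorem~A its integral Chow group of $0$-cycles is $\Z$. The threefold $J$ has $2$-forms, coming from $E_2$, but no $3$-form. Its $0$-cycles are supported on a surface.
\end{example}

\begin{example}
Here are two sources of quotients without $2$-forms, both in arbitrarily high dimension. Let $B$ be an abelian variety of dimension $\frac12[\Q(\zeta_m):\Q]$ with complex multiplication by $\Z[\zeta_m]$, $m\ge3$. Then any finite group of automorphisms of $B^n$ containing the scalars $\mu_m$ satisfies the hypothesis of Theorem~B. Next, let $E$ be any elliptic curve and let $\Lambda$ be a lattice on which $G$ acts absolutely irreducibly. Then $G$ acting on $E\otimes\Lambda$ satisfies it as well.
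\end{example}

\end{document}
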